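\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\usepackage[margin=2cm]{geometry}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wb}{\mathsf{b}}
\newcommand{\wc}{\mathsf{c}}
\newcommand{\ws}{\mathsf{s}}
\newcommand{\ket}[1]{|#1\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Airy phenomenon for interacting quantum walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
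\maketitle

\begin{abstract}
We study many particles that move on Feynman's checkerboard and acquire a phase at each collision. This is the six-vertex model with unitary weights, and its continuous-time version is the XXZ spin chain. Initially the particles fill a half-line at random with density $\rho\in(0,1)$. We prove that the front of the expanding gas, viewed on the scale $t^{1/3}$, converges to the Airy point process in which each point is kept with probability $\rho(1-\rho)$. In particular, the leading particle obeys a thinned Tracy--Widom law. This holds for every mass and every nonzero interaction, whereas for free fermions the probability is $\rho$. Both cases follow from one general theorem. Its proof uses an annihilation operator that evolves exactly like a plane wave and reduces to a free fermion at the front.
\end{abstract}

\section{Introduction}

A basic problem of mathematical physics is to derive the large-time behaviour of an interacting quantum system from its microscopic dynamics. In real time, sums over histories oscillate, and the positivity behind most results on lattice models is lost. In this work we find the law of the front of a gas expanding into vacuum in two such systems: many-particle \emph{Feynman checkers} and the \emph{XXZ chain}.

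For a single particle, the model is a \emph{quantum walk}. Its wave function has a front of width $t^{1/3}$ shaped like the Airy function \cite{Ambainis,SunadaTate}. F.~Kuyanov, M.~Drmota, M.~Skopenkov, and A.~Ustinov \cite{KDSU} found asymptotic formulae uniform in the whole $xt$-plane, and proposed to extend this analysis to the six-vertex model with more general parameters, such as the light-cone lattice of C.~Destri and H.~de~Vega \cite{DdV}. There the additional parameter is an interaction.

Without interaction, the many-particle problem reduces to determinants of one-particle amplitudes. V.~Hunyadi, Z.~R\'acz, and L.~Sasv\'ari \cite{HRS} found the $t^{1/3}$ scaling of the front of free fermions. V.~Eisler and Z.~R\'acz \cite{ER} identified its statistics with those at the edge of the spectrum of a random Hermitian matrix \cite{TW}.

Whether this survives an interaction has been discussed extensively. Generalized hydrodynamics \cite{BCDF,CDY} predicts the profile on the scale $t$, assuming local equilibrium; see \cite{DH} for a discussion of this assumption. On the scale $t^{1/3}$, M.~Fagotti \cite{Fagotti} and V.~Bulchandani and C.~Karrasch \cite{BK} gave heuristic and numerical evidence for Airy-type fronts. For a completely filled half-line in the XXZ chain, the evidence is against the Tracy--Widom law \cite{CDV,Stephan}. For that initial state, A.~Saenz, C.~Tracy, and H.~Widom \cite{STW} derived an exact formula for the law of the leading particle and stated a conjecture on its asymptotics. K.~Fujimoto and T.~Sasamoto \cite{FS} obtained the Tracy--Widom law in the limit of infinite anisotropy, where the amplitudes again become determinants. The law is also known for the \emph{stochastic} six-vertex model \cite{BCG}, whose weights are probabilities rather than amplitudes. We know of no earlier proof of an Airy limit law for the unitary six-vertex model or the XXZ chain at a finite nonzero interaction.

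\subsection{Contributions}

We prove such a law for both models and all nonzero interactions, starting from a randomly filled half-line (Theorems~\ref{th-checkers} and~\ref{th-xxz}). The position and the width of the front are those of a single particle. The interaction shows up only through a thinning of the Airy process, and the thinning does not depend on the strength of the interaction (Tab.~\ref{tab}). So the limit law is discontinuous at the free-fermion point.

We deduce both results from a general theorem (Theorem~\ref{th-general}) with two hypotheses: an exact commutation relation and an inequality for the flux of particles. We use neither local equilibrium nor completeness of the Bethe ansatz. The only external inputs are the Yang--Baxter equation and basic properties of the Airy process.

\begin{table}[h]
\centering
\caption{Free and interacting fronts for initial density $\rho$.}\label{tab}
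\smallskip
\begin{tabular}{lll}
\toprule
 & \textbf{Free fermions} & \textbf{Any nonzero interaction}\\
\midrule
Operator evolving like a plane wave & $\sum_x z^xf_x$ & $Z(z)$, see \eqref{eq-Z}\\
Its initial correlations & determinantal & determinantal in the limit\\
Kernel of the front & $\rho\,K_{\Ai}$ & $\rho(1-\rho)\,K_{\Ai}$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Main idea}

For one particle, the Airy function arises because the Fourier transform is multiplied by a phase $e^{it\varphi(q)}$, and two saddle points collide at the front. We find a substitute for the Fourier transform that works at positive density.

\paragraph{An operator that evolves exactly}
We send an auxiliary system, the \emph{carrier}, along the chain. It comes from the vacuum, picks up and drops particles, holds at most two of them, and eventually absorbs one particle and stops. The sum over all stopping points is an annihilation operator $Z(z)$. By the Yang--Baxter equation, time evolution multiplies $Z(z)$ by the one-particle phase. As in \cite{KDSU}, we then move the momentum into the complex plane, where each step of the carrier is a strict contraction.

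\paragraph{At the front it is a free fermion}
A particle can keep up with the front only if its momentum is close to the fastest one. Together with the Pauli principle, this forces the front to be dilute and its wave function to vary slowly. On such states, an exact identity shows that $Z(z)$ is close to the Fourier transform of the Jordan--Wigner fermion.

\paragraph{At time zero it is computable}
The initial correlations of several operators $Z(z)$ are products of finite matrices. Near the fastest momentum they converge to a Cauchy determinant with prefactor a power of $\rho(1-\rho)$. This number agrees with the occupation of one-strings in the thermodynamic Bethe ansatz at infinite temperature \cite{Takahashi}.

\medskip
Several tools are borrowed. The carrier is the fused $R$-matrix of \cite{KRS}, and its name comes from the box--ball system \cite{TM}. The operator $Z(z)$ is an analogue of the quantum reflection coefficient \cite{CTW}. Averaging higher-spin transfer matrices over a product state is a method of \cite{IMP}, and Lemma~\ref{lm-ergodic} adapts a standard argument for finitely correlated states \cite{FNW}. Exponential weights go back to \cite{CT}.

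\subsection{Organization of the paper}

In Sec.~\ref{sec-statements}, we define the models and state the results. In Sec.~\ref{sec-carrier}, we construct and study $Z(z)$. In Sec.~\ref{sec-airy}, we state the general theorem, prove it, and apply it to the two models. Sec.~\ref{sec-future} lists open questions. Two elementary computations are postponed until Appendix~\ref{sec-appendix}.

\section{Statements}\label{sec-statements}

\subsection{Main notions}

\begin{definition}\label{def-checkers}
Fix a \emph{mass} $m>0$ and a \emph{collision phase} $\vartheta\in(-\pi,\pi]$. The \emph{vertices} are the points $(x,t)\in\mathbb Z^2$ with $x+t$ even. \emph{Edges} join $(x,t)$ to $(x\pm1,t+1)$, and the edges between times $t$ and $t+1$ form \emph{layer} $t$. A \emph{history} is a finite set of \emph{occupied} edges in layers $0,\dots,t$ such that each vertex between these layers has equally many occupied incoming and outgoing edges. Its weight is the product, over these vertices, of
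\[
1\ \text{(empty)},\qquad \frac1{\sqrt{1+m^2}}\ \text{(straight)},\qquad \frac{-im}{\sqrt{1+m^2}}\ \text{(turn)},\qquad e^{i\vartheta}\ \text{(four occupied edges)}.
\]
Given layer $0$, the probability of a configuration in layer $t$ is the squared modulus of the total weight of the histories joining the two.
\end{definition}

The vertex weights form a unitary matrix, so these probabilities add up to one. For one particle we recover Feynman checkers \cite{KDSU,SU}. The value $\vartheta=\pi$ is the sign rule for non-interacting fermions.

\begin{definition}
Let $\cH$ be the $\ell^2$-space on finite subsets of $\mathbb Z$, viewed as configurations of particles. Let $a_x$ remove a particle from the site $x$, and put $n_x:=a_x^*a_x$. The \emph{XXZ chain} with anisotropy $\Delta\in\mathbb R$ evolves by $e^{-itH}$, where
\[
H:=\sum_{x\in\mathbb Z}\Bigl(\tfrac12(a_x^*a_{x+1}+a_{x+1}^*a_x)+\Delta\,n_xn_{x+1}\Bigr).
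\]
\end{definition}

Up to a constant and a multiple of the particle number, $H=\sum_x(S^1_xS^1_{x+1}+S^2_xS^2_{x+1}+\Delta S^3_xS^3_{x+1})$. The value $\Delta=0$ gives free fermions.

\begin{definition}
For $0<\varkappa\le1$, the \emph{thinned Airy process} is the determinantal point process on $\mathbb R$ with kernel $\varkappa K_{\Ai}$, where
\[
K_{\Ai}(s,s'):=\int_0^\infty\Ai(s+u)\Ai(s'+u)\,du.
\]
Denote by $\mathcal A_\varkappa(s)$ the number of its points in $(s,+\infty)$.
\end{definition}

This process is obtained from the Airy process by keeping each point independently with probability $\varkappa$. We have $\E(1-\xi)^{\mathcal A_\varkappa(s)}=\det(1-\xi\varkappa K_{\Ai})_{L^2(s,\infty)}$, and all exponential moments of $\mathcal A_\varkappa(s)$ are finite \cite{Soshnikov,TW}.

\subsection{Main results}

Throughout, $0<\rho<1$ and
\[
\varkappa:=\rho(1-\rho).
\]

\begin{theorem}[Front of interacting checkers]\label{th-checkers}
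Let $m>0$, $|\vartheta|<\pi$, and $\hat v:=1/\sqrt{1+m^2}$. Let each edge of layer $0$ in the strip $-2t\le x\le0$ be occupied independently with probability $\rho$, and let the other edges of this layer be empty. For a vertex $(x,t)$, let $N(x,t)$ be the number of occupied edges of layer $t$ to the right of $x$. If
\[
t\to\infty\qquad\text{and}\qquad\frac{x-\hat vt}{\hat v\,(m^2t/2)^{1/3}}\to s\in\mathbb R,
\]
then $N(x,t)$ converges in distribution to $\mathcal A_\varkappa(s)$. In particular,
\[
\mathbb P\bigl(N(x,t)=0\bigr)\to\det\bigl(1-\rho(1-\rho)K_{\Ai}\bigr)_{L^2(s,\infty)}.
\]
\end{theorem}

Edges to the left of $-2t$ cannot influence $N(x,t)$, so one may fill the whole half-line instead.

\begin{theorem}[Front of the XXZ chain]\label{th-xxz}
Let $\Delta\ne0$. Let the sites $1,\dots,L$, where $L=L(t)\ge t$ is arbitrary, be occupied independently with probability $\rho$, and let the other sites be empty. Let $x_1<x_2<\dots$ be the positions of the particles measured at time $t$. As $t\to\infty$, for each fixed $k$ the random variables
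\[
\frac{-x_j-t}{(t/2)^{1/3}},\qquad j=1,\dots,k,
\]
converge jointly in distribution to the $k$ largest points of the thinned Airy process with $\varkappa=\rho(1-\rho)$.
\end{theorem}

\subsection{Notation and conventions}

Put $J_x:=(-1)^{\sum_{y<x}n_y}$ and $f_x:=a_xJ_x$. The operators $f_x$ satisfy the canonical anticommutation relations. Hence $\sum_x\phi(x)f_x$ has norm $\|\phi\|_{\ell^2}$. For distinct sites, $\|f_{x_k}\cdots f_{x_1}\Psi\|^2$ is the probability that all of them are occupied in the state $\Psi$.

Let $\cH_{\ge y}\subset\cH$ consist of the vectors with no particles on the sites $x<y$. Let $\cD$ consist of the vectors with boundedly many particles whose distance to $\cH_{\ge-y}$ is $O(e^{-Ay})$, as $y\to+\infty$, for each $A$.

We represent the random configuration on $1,\dots,L$ by one unit vector $\Psi_0$, with an extra tensor factor that records the configuration. No operator acts on this factor, and we omit it. The state of one such site is $\mu:=\operatorname{diag}(1-\rho,\rho)$. The letters $c,C$ denote positive constants that may change from line to line.

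\section{The carrier}\label{sec-carrier}

\subsection{Definition}

Fix $\Delta>0$ and $z_*=e^{ip_*}$ with $\cos p_*\le0$. We write $z=e^{ip}=z_*e^{iq}$ with $|\Re q|,|\Im q|\le q_0$. The constant $q_0>0$ is small and is decreased when needed. Put
\[
D:=2\Delta z-1,\qquad r:=\sqrt{2\Delta(z^2-2\Delta z+1)},\qquad\nabla_x:=f_{x+1}-\bar z_*f_x .
\]
Neither $D$ nor $r$ vanishes near $z_*$, and we fix an analytic branch of $r$.

The \emph{carrier} is the space $\mathbb C^3$ with basis $\ket0,\ket1,\ket2$. We write $\ket{j;e}$ for $j$ particles in the carrier and $e\in\{0,1\}$ particles on a site, and denote these two occupation numbers by $n_c$ and $n_s$. The operator $V=V(z)$ on $\mathbb C^3\otimes\mathbb C^2$ fixes $\ket{0;0}$ and $\ket{2;1}$. On each of the ordered pairs $(\ket{0;1},\ket{1;0})$ and $(\ket{2;0},\ket{1;1})$, it acts by the matrix
\[
B:=\frac1D\begin{pmatrix}1&r\\r&z\end{pmatrix}.
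\]
The \emph{stopping map} $\tau\colon\mathbb C^3\otimes\mathbb C^2\to\mathbb C^2$ vanishes on $\ket{0;0}$ and $\ket{2;1}$, and
\[
\tau\ket{0;1}=\frac{\Delta z-1}D\ket0,\quad\tau\ket{1;0}=-\frac r{2D}\ket0,\quad\tau\ket{2;0}=-\frac{\Delta z-1}D\ket1,\quad\tau\ket{1;1}=\frac r{2D}\ket1 .
\]
An index $x$ indicates action on the carrier and the site $x$. Define
\begin{equation}\label{eq-Z}
Z(z)\Psi:=\sum_xz^x\,\tau_xV_{x-1}V_{x-2}\cdots\bigl(\ket0\otimes\Psi\bigr).
\end{equation}

\begin{lemma}[Contraction]\label{lm-contraction}
For $\Im q\ge0$, we have $\|zV\|\le e^{-c\Im q}$. For real $q$, the operator $V$ is unitary, and there is a constant $c_0<1$ such that
\begin{equation}\label{eq-drain}
\|n_cV\psi\|\le c_0\|n_c\psi\|+2\|n_s\psi\|\qquad\text{for each }\psi.
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{sec-appendix}. By the lemma, for $\Im q>0$ and $x\ge y$,
\begin{equation}\label{eq-term}
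\text{the $x$-th term of \eqref{eq-Z} has norm at most }C|z|^ye^{-c(x-y)\Im q}\text{ on }\cH_{\ge y}.
\end{equation}
Thus $Z(z)$ maps $\cH_{\ge y}$ to itself with norm at most $C|z|^y/\Im q$, and it maps $\cD$ to itself.

It is convenient to add to the carrier a fourth state $\ws$, meaning ``stopped''. Let $\widehat V$ act on $(\mathbb C^3\oplus\mathbb C\ws)\otimes\mathbb C^2$ as $zV+\ws\otimes\tau$ on the first summand and as the identity on the second. Then
\begin{equation}\label{eq-hat}
Z(z)=z^y\lim_{n\to\infty}\langle\ws|\widehat V_n\cdots\widehat V_{y+1}\widehat V_y\ket0\qquad\text{on }\cH_{\ge y},
\end{equation}
where $\langle\ws|$ extracts the coefficient of $\ws$.

\subsection{Commutation relations}

Let $0<|\wb|<1$, $\Re(1/\wb)=\Delta$, and $\wc^2=1+\wb^2-2\Delta\wb$. Then $\wc/\wb$ is imaginary and $|\wb|^2+|\wc|^2=1$. Let the \emph{gate} $R$ on $\mathbb C^2\otimes\mathbb C^2$ fix $\ket{00}$ and $\ket{11}$ and act on $(\ket{01},\ket{10})$ by the unitary matrix $\left(\begin{smallmatrix}\wb&\wc\\\wc&\wb\end{smallmatrix}\right)$. An empty extra site, the \emph{probe}, meets the sites of the chain in increasing order and interacts with each of them by $R$. Since $|\wb|<1$, it ends up empty. This defines an isometry $U$ of $\cH$, the \emph{sweep}. It preserves each $\cH_{\ge y}$ and does not depend on the sign of $\wc$.

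\begin{lemma}[Commutation]\label{lm-commutation}
Let $z=z_*e^{iq}$ and $z'=z_*e^{iq'}$ with $\Im q,\Im q'>0$. On $\cD$ we have
\begin{align}
Z(z)\,U&=\lambda(z)\,UZ(z),&&\text{where }\lambda(z):=\frac{z+\wb-2\Delta\wb z}{1-\wb z},\label{eq-ZU}\\
Z(z)Z(z')&=S(z,z')\,Z(z')Z(z),&&\text{where $S$ is a scalar tending to $-1$ as }z,z'\to z_*.\label{eq-ZZ}
\end{align}
\end{lemma}

\begin{proof}
Write $\Delta=\cos\gamma$ with $\gamma$ real or imaginary. Put $[u]:=\sin(\gamma u)/\sin\gamma$, or $[u]:=u$ if $\Delta=1$. Let $R(u)$ multiply $\ket{00}$ and $\ket{11}$ by $[u+1]$ and act on $(\ket{01},\ket{10})$ by $\left(\begin{smallmatrix}[u]&1\\1&[u]\end{smallmatrix}\right)$. The Yang--Baxter equation \cite[Ch.~9]{Baxter} states that
\[
R_{12}(u-u')R_{13}(u)R_{23}(u')=R_{23}(u')R_{13}(u)R_{12}(u-u').
\]
Choose $u,u_0\in\mathbb C$ with $z=[u+1]/[u]$ and $\wb=[u_0]/[u_0+1]$. Then $[u+2]=D[u]$ and $r^2=2\Delta/[u]^2$. We may assume $r=\sqrt{2\Delta}/[u]$ and $R=R(u_0)/[u_0+1]$, because the signs of $r$ and $\wc$ do not affect $Z$ and $U$.

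We first realize the carrier as two spaces $\mathbb C^2$, labelled $1$ and $2$. Let $\ket\pm:=\ket{10}\pm\ket{01}$, and let $s$ label the site. The operator $R_{2s}(u+1)R_{1s}(u)$ acts by
\begin{align*}
\ket{00;0}&\mapsto[u+1][u+2]\,\ket{00;0},\qquad\qquad\ket{-;0}\mapsto[u][u+2]\,\ket{-;0},\\
\ket{00;1}&\mapsto[u][u+1]\,\ket{00;1}+\Delta[u+1]\,\ket{+;0}+(\Delta z-1)[u]\,\ket{-;0},\\
\ket{+;0}&\mapsto2[u+1]\,\ket{00;1}+[u+1]^2\,\ket{+;0}-\ket{-;0}.
\end{align*}
The other four images follow by exchanging $0$ and $1$ everywhere. Hence
\[
\widehat V=\frac{R_{2s}(u+1)R_{1s}(u)}{[u][u+2]}\quad\text{in the basis}\quad\ket0=\ket{00},\ \ \ket1=\sqrt{\Delta/2}\,\ket+,\ \ \ket2=\ket{11},\ \ \ws=\ket-/[u].
\]

Let $\mathbf V:=\widehat V_n\cdots\widehat V_y$, and let $\mathbf R$ be the product of the gates between the probe and the same sites. Put $d:=u-u_0$, and let $X$ be the operator $R_{2p}(d+1)R_{1p}(d)/([d][d+2])$ acting on the carrier and the probe $p$. Repeated use of the Yang--Baxter equation gives $X\mathbf V\mathbf R=\mathbf R\mathbf VX$. Apply both sides to the empty carrier, the empty probe, and a vector of $\cH_{\ge y}$, and take the coefficient of $\ws$.

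On the right side, $X$ acts as the scalar $[d+1]/[d]$. On the left side, $X$ acts as the identity on the stopped component. The remaining component of $\mathbf V\ket0$ is a product of the operators $zV$, so its norm tends to zero as $n\to\infty$. By \eqref{eq-hat}, we get $Z(z)U=\frac{[d+1]}{[d]}UZ(z)$. This is \eqref{eq-ZU}, because $[u-u_0]=[u][u_0+1]-[u+1][u_0]$.

To get \eqref{eq-ZZ}, replace the probe by a second carrier with parameter $u'$, that is, by two probes with parameters $u'$ and $u'+1$. Its product $\mathbf V'$ is bounded uniformly in $n$, so the same argument applies. With $d:=u-u'$, it gives
\[
S=\frac{[d+1]}{[d]}\cdot\frac{[d]}{[d-1]}\to-1\qquad\text{as }d\to0.
\]
The isolated values of $d$ at which a denominator vanishes, and the extension to $\cD$, are handled by continuity.
\end{proof}

\subsection{Comparison with free fermions}

Let $W=\{x_-,\dots,x_+\}$ be an interval of sites and $n\ge1$. Let $\cH_W$ consist of the vectors of $\cH_{\ge x_-}$ with at most $n$ particles in $W$. Let $Z^W(z)$ be the part of the sum \eqref{eq-Z} with $x\in W$. Both $Z^W(z)$ and $f_x$, where $x\in W$, preserve $\cH_W$. Put
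\[
\cK(\Psi)^2:=\sum_{x<x_+}\|\nabla_x\Psi\|^2.
\]

\begin{lemma}[Dilute states]\label{lm-free}
For real $q$ and $\Psi\in\cH_W$, we have $\|Z^W(z)\Psi\|\le C\sqrt{n|W|}\,\|\Psi\|$ and
\[
\Bigl\|Z^W(z)\Psi-\sum_{x\in W}z^xf_x\Psi\Bigr\|\le C|W|\sqrt n\,\bigl(\cK(\Psi)+|q|\sqrt n\,\|\Psi\|\bigr).
\]
\end{lemma}

\begin{proof}
Let $y\in W$, and let $\psi$ be a state of the carrier and the chain with at most $n$ particles in $W$. Put
\[
\psi_x:=V_{x-1}\cdots V_y\psi\qquad\text{and}\qquad\mathcal G_y\psi:=\sum_{x=y}^{x_+}z^x\tau_x\psi_x.
\]
By unitarity $\|n_x\psi_x\|=\|n_x\psi\|$, and the squares of these numbers add up to at most $n\|\psi\|^2$. By \eqref{eq-drain} and Young's inequality for convolutions, also $\sum_x\|n_c\psi_x\|^2\le Cn\|\psi\|^2$. Since $\tau\ket{0;0}=0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-G}
\|\mathcal G_y\psi\|\le C\sqrt{n|W|}\,\|\psi\|.
\end{equation}
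This contains the first assertion.

For the second one, put $\eta:=-2\Delta z/r$ and $\psi_x^0:=\ket0\otimes J_x\Psi+\eta\ket1\otimes f_x\Psi$. We have $1+r\eta=-D$ and $r+z\eta=D\eta/z$. Since the site $x$ is empty in $f_x\Psi$, it follows that
\[
V_x\psi_x^0=\ket0\otimes J_{x+1}\Psi+\eta z^{-1}\ket1\otimes f_x\Psi,\qquad\tau_x\psi_x^0=f_x\Psi .
\]
Thus $V_y\psi_y^0=\psi^0_{y+1}+e_y$, where $e_y:=\eta\ket1\otimes(z^{-1}f_y-f_{y+1})\Psi$. Also, $\psi^0_{x_--1}=\ket0\otimes\Psi$. Iterating, we get the identity
\[
Z^W(z)\Psi=\sum_{x\in W}z^xf_x\Psi+\sum_{y=x_--1}^{x_+-1}\mathcal G_{y+1}e_y .
\]
It remains to apply \eqref{eq-G}, the bound $\|e_y\|\le C(\|\nabla_y\Psi\|+|q|\,\|f_y\Psi\|)$, and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Correlations in the initial state}

\begin{proposition}[Cauchy determinant]\label{prop-cauchy}
Fix $k$, and let $L\ge\ell^2$. Let $z_j=z_*e^{-\zeta_j/\ell}$ and $z'_j=z_*e^{-\zeta'_j/\ell}$, where $\Re\zeta_j=\Re\zeta'_j=1$. Then
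\[
\ell^{-k}\bigl\langle Z(z_k')\cdots Z(z_1')\Psi_0,\ Z(z_k)\cdots Z(z_1)\Psi_0\bigr\rangle\to\varkappa^k\det\Bigl[\frac1{\zeta_i+\bar\zeta'_j}\Bigr]_{i,j=1}^k\qquad\text{as }\ell\to\infty.
\]
The left side is bounded uniformly in large $\ell$ and in $|\Im\zeta_j|,|\Im\zeta'_j|\le q_0\ell$, where $q_0$ depends on $k$.
\end{proposition}

We need the following lemma. Let $\omega$ be the state of the carrier proportional to $\operatorname{diag}(1,\nu,\nu^2)$, where $\nu:=\rho/(1-\rho)$. Let $\mathbf V_j$ be the product of the unitaries $z_*V(z_*)$ for $j$ carriers that meet one site in turn. For a linear map $X\colon(\mathbb C^3)^{\otimes j'}\to(\mathbb C^3)^{\otimes j}$, put
\[
\cE_{jj'}(X):=\tr_{\rm site}\bigl[\mathbf V_j(X\otimes\mu)\mathbf V_{j'}^*\bigr].
\]

\begin{lemma}[Ergodicity]\label{lm-ergodic}
For $j\ne j'$, the number $1$ is not an eigenvalue of $\cE_{jj'}$. It is a simple eigenvalue of $\cE_{jj}$, with spectral projection $X\mapsto(\tr X)\,\omega^{\otimes j}$.
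\end{lemma}

\begin{proof}
The state $\Omega:=\omega^{\otimes j}\otimes\mu$ is a function of the total number of particles. Hence it commutes with each factor of $\mathbf V_j$, and $\cE_{jj}$ fixes $\omega^{\otimes j}$.

Let $Y$ be a fixed point of the transpose of $\cE_{jj'}$. This means that $Y=\tr_{\rm site}[(1\otimes\mu)Y']$, where $Y':=\mathbf V_{j'}^*(Y\otimes1)\mathbf V_j$. For the inner product $\tr(\Omega X_1^*X_2)$, the operator $Y\otimes1$ is an orthogonal projection of $Y'$ and has the same norm. Thus $Y'=Y\otimes1$. So $Y^*Y\otimes1$ commutes with $\mathbf V_j$, and $YY^*\otimes1$ commutes with $\mathbf V_{j'}$.

Any operator $A$ such that $A\otimes1$ commutes with $\mathbf V_j$ is a scalar. Indeed, its expectation does not change when the carriers travel through empty sites. By \eqref{eq-drain}, the first carrier then empties, and the occupation of the sites it leaves behind tends to zero. Hence the second carrier empties as well, and so on. So the expectation of $A$ in any state equals that in the empty state.

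Therefore $Y$ is a multiple of a unitary. For $j\ne j'$, the dimensions differ, so $Y=0$. For $j=j'$, the operator $Y$ is itself a scalar. Finally, $\cE_{jj}$ is a contraction in the trace norm, so it has no Jordan block at $1$.
\end{proof}

Let $\cE_{10}(X)$ be viewed as a vector of $\mathbb C^3$, and define two constants at $z=z_*$:
\begin{equation}\label{eq-constants}
\begin{aligned}
\sigma&:=1+\tr\bigl[(\omega\otimes\mu)\,zV^{-1}\partial_zV\bigr],\\
\alpha&:=\tr\bigl[\tau(\omega\otimes\mu)\tau^*\bigr]+2\Re\tr\bigl[\tau\bigl((1-\cE_{10})^{-1}X_1\otimes\mu\bigr)\bigr],\qquad X_1:=\tr_{\rm site}\bigl[zV(\omega\otimes\mu)\tau^*\bigr].
\end{aligned}
\end{equation}

\begin{lemma}[Occupation]\label{lm-constants}
We have $\sigma>0$ and $\alpha=\varkappa\sigma$.
\end{lemma}

This is a direct computation; see Appendix~\ref{sec-appendix}.

\begin{proof}[Proof of Proposition~\ref{prop-cauchy}]
By \eqref{eq-term}, stopping all the sums at the site $L$ causes an error $O(\ell^{2k}e^{-cL/\ell})$. So we may assume that all sites $x\ge1$ are in the state $\mu$. Consider the map
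\[
\cE(X):=\tr_{\rm site}\bigl[\widehat V^{(k)}(z_k)\cdots\widehat V^{(1)}(z_1)\,(X\otimes\mu)\,\bigl(\widehat V^{(k)}(z'_k)\cdots\widehat V^{(1)}(z'_1)\bigr)^*\bigr],
\]
where the superscript numbers the carriers. By \eqref{eq-hat}, up to the factor $\prod_jz_j\bar z_j'\to1$, the inner product is the limit of the $(\ws\cdots\ws,\ws\cdots\ws)$ entry of $\cE^n(\ket{0\cdots0}\langle0\cdots0|)$ as $n\to\infty$.

The map $\cE$ is block triangular. Its diagonal blocks $\cE_{I,I'}$ are indexed by the sets $I,I'\subset\{1,\dots,k\}$ of carriers that have not stopped in the left and right factors. The block $\cE_{\varnothing,\varnothing}$ equals $1$. The other ones have norm at most $e^{-c/\ell}$ with respect to the trace norm, by Lemma~\ref{lm-contraction}. So the inner product is a finite sum over strictly decreasing chains of pairs $(I,I')$, from the full pair to the empty one. Each term is an alternating product of resolvents $(1-\cE_{I,I'})^{-1}$ and bounded off-diagonal blocks.

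If $|I|\ne|I'|$, the resolvent is bounded for small $q_0$ by Lemma~\ref{lm-ergodic}. If $|I|=|I'|\ge1$, it is $O(\ell)$. A chain contains at most $k$ pairs of the latter, \emph{balanced}, type. This proves the uniform bound.

Now fix $\zeta_j$ and $\zeta'_j$. For a balanced pair of size $j$, first-order perturbation theory gives
\[
\ell^{-1}(1-\cE_{I,I'})^{-1}X\to\frac{(\tr X)\,\omega^{\otimes j}}{\sigma\bigl(\sum_{i\in I}\zeta_i+\sum_{i\in I'}\bar\zeta'_i\bigr)} .
\]
Each carrier contributes the same constant $\sigma$ because $\Omega$ commutes with each factor of $\mathbf V_j$. Only the chains with $k$ balanced pairs survive in the limit. Such a chain determines the orders $\pi,\pi'\in S_k$ in which the carriers of the two factors stop. Hence the limit equals
\begin{equation}\label{eq-orders}
\sigma^{-k}\sum_{\pi,\pi'\in S_k}A_{\pi,\pi'}\int_{0<u_1<\dots<u_k}\exp\Bigl(-\sum_j\bigl(\zeta_{\pi(j)}+\bar\zeta'_{\pi'(j)}\bigr)u_j\Bigr)du
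\end{equation}
for some constants $A_{\pi,\pi'}$. Each of them is a product of $k$ amplitudes, one for each passage to the next balanced pair or to the empty pair.

If $\pi=\pi'=\mathrm{id}$, each of these amplitudes equals $\alpha$. Indeed, the carrier that stops meets each site before the remaining ones do. The remaining ones act unitarily and disappear under the trace. The three terms of $\alpha$ correspond to the carrier stopping in both factors at the same site, or in one factor first. Thus $A_{\mathrm{id},\mathrm{id}}=\alpha^k$.

The integrals in \eqref{eq-orders} are Laplace transforms of mutually singular measures on $\mathbb R^{2k}$, so they are linearly independent. By \eqref{eq-ZZ}, the limit is antisymmetric in $\zeta_1,\dots,\zeta_k$ and in $\zeta'_1,\dots,\zeta'_k$. Hence $A_{\pi,\pi'}=\alpha^k\sgn\pi\sgn\pi'$. Then \eqref{eq-orders} equals $(\alpha/\sigma)^k\det[1/(\zeta_i+\bar\zeta'_j)]$, and Lemma~\ref{lm-constants} completes the proof.
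\end{proof}

\section{Airy phenomenon}\label{sec-airy}

\subsection{General Airy phenomenon}

Let $U_t$ be a semigroup of isometries of $\cH$ preserving $\cD$ and the number of particles. The time $t\ge0$ is either real or integer. In the latter case, $\partial_t$ means the forward difference, and integrals over $t$ mean sums.

Put $G(y):=1/(1+e^y)$. A \emph{profile of width $h$ and height $M$} is a finite sum
\[
g(x)=\sum_i\theta_i\,G\bigl((x-s_i)/h\bigr),\qquad\text{where }\theta_i>0\text{ and }\sum_i\theta_i=M.
\]
It decreases and satisfies $h|g'|\le g$, $h|g''|\le|g'|$, and $h^2|g'''|\le|g'|$. Put $N(g):=\sum_xg(x)n_x$. We make two assumptions, for some $\Delta$ and $z_*$ as in Sec.~\ref{sec-carrier} and some $v\in\mathbb R$, $\beta>0$.

\begin{itemize}
\item[(A)] \emph{Exact evolution.} For $\Im q>0$, we have $Z(z)U_t=e^{it\varphi(q)}U_tZ(z)$ on $\cD$. Here $\varphi$ is analytic near $0$, real on the real axis, and $\varphi'(q)=v+\beta q^2+O(q^3)$.
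\item[(B)] \emph{Flux inequality.} Let $g$ be a profile of height $M$ and sufficiently large width $h$, and put $g_t(x):=g(x-vt)$. For each $0<|\theta|\le1$ and $\Psi\in\cD$, the vector $\Phi_t:=e^{\theta N(g_t)/2}U_t\Psi$ satisfies
\[
\theta^{-1}\partial_t\|\Phi_t\|^2\le\sum_x|g_t'(x)|\bigl(Ch^{-2}\|f_x\Phi_t\|^2-c\|\nabla_x\Phi_t\|^2\bigr).
\]
The constants and the required lower bound on $h$ do not depend on $\theta$, $\Psi$, or the points $s_i$.
\end{itemize}

\begin{theorem}\label{th-general}
Assume \textup{(A)} and \textup{(B)}. Let $T\to\infty$, $L\ge T$, and $\ell:=(\beta T)^{1/3}$. Let $\cN_t(y)$ be the number of particles on the sites $x\le vt+y\ell$ in the state $\Psi_t:=U_t\Psi_0$. Then for any $y_1,\dots,y_j\in\mathbb R$, the vector $(\cN_T(y_i))_{i\le j}$ converges in distribution to $(\mathcal A_\varkappa(-y_i))_{i\le j}$.
\end{theorem}

In the next two subsections we impose the assumptions of the theorem and put $\Lambda:=\log^2T$. We write $X\lessapprox Y$ if $X\le C\Lambda^CY$. A quantity is \emph{negligible} if it is $O(e^{-A\Lambda})$ for each $A$. Expectations and probabilities refer to the state $\Psi_t$.

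\subsection{The front is dilute}

\begin{lemma}\label{lm-dilute}
Let $T/2\le t\le2T$, and put $g^0_t(x):=G\bigl((x-vt)/(\Lambda^2\ell)\bigr)$.
\begin{itemize}
\item[(a)] For each $A$ and $j\ge0$, there is a particle at some $x\le vt-j\ell$ with probability at most $C_A\ell e^{-Aj}$.
\item[(b)] We have $\E\exp(N(g_t^0)/2)\le\exp(C\Lambda^4)$. Hence $\E N(g_t^0)\le C\Lambda^4$, and there are more than $\Lambda^5$ particles on the sites $x\le vt+\Lambda^2\ell$ with probability at most $\exp(-c\Lambda^5)$.
\item[(c)] Each subinterval of $[T/2,2T]$ of length $T\Lambda^{-8}$ contains a \emph{good} time $t$, that is, one with
\[
\sum_{|x-vt|\le\Lambda^2\ell}\|\nabla_x\Psi_t\|^2\lessapprox\ell^{-2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Letting $\theta\to0$ in (B), we get
\begin{equation}\label{eq-linear}
\partial_t\,\E N(g_t)\le Ch^{-3}\,\E N(g_t)-c\sum_x|g'_t(x)|\,\|\nabla_x\Psi_t\|^2 .
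\end{equation}

(a) Take $g(x)=G(A(x+j\ell)/\ell)$ with $A\ge1$. At time zero, $N(g)\le\ell e^{-Aj}$. By \eqref{eq-linear}, the expectation grows by a factor at most $e^{CA^3}$ up to time $2T$. Apply Markov's inequality.

(b) We use the Pauli principle in the following form. If $I$ is an interval of $\lceil h\rceil$ sites and $A\ge1$, then
\begin{equation}\label{eq-pauli}
Ah^{-2}\sum_{x\in I}f_x^*f_x-\sum_{x,x+1\in I}\nabla_x^*\nabla_x\le CA^{3/2}h^{-2}.
\end{equation}
Indeed, the left side is the second quantization of $Ah^{-2}$ minus an operator unitarily equivalent to the Neumann Laplacian on $I$. The eigenvalues of the latter are $4\sin^2(\pi j/2|I|)$, where $0\le j<|I|$. So the difference has at most $C\sqrt A$ positive eigenvalues, and their sum bounds the left side.

Now let the width grow with time. For $0\le t\le2T$, put
\[
h_t:=\Lambda^2(\Lambda^6+2\beta t)^{1/3},\qquad g_t(x):=G\bigl((x-vt)/h_t\bigr),\qquad F(t):=\E e^{N(g_t)}.
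\]
Write $h:=h_t$ and $y:=(x-vt)/h$. Per unit time, the growth of the width changes $g_t(x)$ by at most $C\Lambda^6h^{-3}|y|e^{-|y|}$. For real $t$, assumption (B) with $\theta=1$ therefore gives
\begin{equation}\label{eq-growth}
\partial_tF\le\sum_xh^{-1}e^{-|y|}\bigl(C\Lambda^6(1+|y|)h^{-2}\|f_x\Phi\|^2-c\|\nabla_x\Phi\|^2\bigr),\qquad\text{where }\Phi:=e^{N(g_t)/2}\Psi_t.
\end{equation}
For integer $t$, we first widen the profile to $\tilde g(x):=G((x-vt)/h_{t+1})$ and put $\Phi:=e^{N(\tilde g)/2}\Psi_t$. Since $e^{-X}\ge1-X$, we have $\|\Phi\|^2-F(t)\le\sum_x|\tilde g(x)-g_t(x)|\,\|f_x\Phi\|^2$. Then we apply (B) with width $h_{t+1}$ and again obtain \eqref{eq-growth}, now with $h:=h_{t+1}$. Here $\|\Phi\|^2\le CF(t)$, because $\sum_x|\tilde g(x)-g_t(x)|\le C$.

Split $\mathbb Z$ into intervals of $\lceil h\rceil$ sites and apply \eqref{eq-pauli} to each of them. We get
\[
\partial_tF\le C\Lambda^9h_t^{-3}F=\frac{C\Lambda^3}{\Lambda^6+2\beta t}\,F.
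\]
Since $\log F(0)\le Ch_0=C\Lambda^4$, it follows that $\log F(t)\le C\Lambda^4$. For $t\ge T/2$, we have $h_t\ge\Lambda^2\ell$ and hence $g_t^0\le2g_t$. This proves the first bound. The other two follow by Jensen's and Markov's inequalities.

(c) Integrate \eqref{eq-linear} for $g_t^0$ over the subinterval. By (b), the integral of $\sum_x|(g_t^0)'(x)|\,\|\nabla_x\Psi_t\|^2$ is at most $C\Lambda^4$. Since $|(g^0_t)'|\ge c/(\Lambda^2\ell)$ in the required range of $x$, at some time the required sum is at most $C\Lambda^{14}\ell/T$.
\end{proof}

\subsection{Proof of the general Airy phenomenon (Theorem~\ref{th-general})}

In the first three steps, $t=t(T)$ is a good time with $t/T\to1$. Fix $k\ge1$ and $K\in\mathbb R$, and put
\[
W:=\mathbb Z\cap[vt-\Lambda\ell,\,vt+\Lambda^2\ell],\qquad W':=\{x\in W:x\le vt+K\ell\},\qquad n:=\Lambda^5 .
\]
Let $\Psi$ be the orthogonal projection of $\Psi_t$ onto $\cH_W$. By Lemma~\ref{lm-dilute}, the norm $\|\Psi-\Psi_t\|$ is negligible and $\cK(\Psi)\lessapprox\ell^{-1}$. Put $w:=\ell\Lambda^{-b}$, where the constant $b\ge1$ is so large that $n^{k/2}w\,\cK(\Psi)\to0$. For $x\in W'$, define
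\[
Z_x:=\frac1{2\pi}\int_{-q_0+i/\ell}^{q_0+i/\ell}e^{-w^2q^2}z^{-x}Z(z)\,dq,\qquad\tilde f_x:=\frac1{2\pi}\int_{-q_0}^{q_0}e^{-w^2q^2}\sum_{y\in W}z^{y-x}f_y\,dq .
\]

\paragraph{Step 1: smoothing the fermions}
We show that
\begin{equation}\label{eq-step1}
\sum_{x_1,\dots,x_k\in W'}\bigl\|(\tilde f_{x_k}\cdots\tilde f_{x_1}-f_{x_k}\cdots f_{x_1})\Psi\bigr\|^2\to0 .
\end{equation}
Up to a negligible error, the coefficient of $z_*^df_{x+d}$ in $\tilde f_x$ is the Gaussian $e^{-d^2/4w^2}/(2w\sqrt\pi)$. The sum of these Gaussians over $|d|\le\Lambda\ell$ is $1$, again up to a negligible error. The difference $z_*^df_{x+d}-f_x$ is a sum of $|d|$ consecutive operators $\nabla_y$ with unimodular coefficients. By Minkowski's inequality,
\[
\Bigl(\sum_{x\in W'}\|(\tilde f_x-f_x)\Psi\|^2\Bigr)^{1/2}\le Cw\,\cK(\Psi)+\text{negligible}.
\]
For $\Phi\in\cH_W$, both $\sum_{x\in W'}\|f_x\Phi\|^2$ and $\sum_{x\in W'}\|\tilde f_x\Phi\|^2$ are at most $Cn\|\Phi\|^2$. Replace the factors in \eqref{eq-step1} one at a time, and use anticommutation to let the difference act first. Then \eqref{eq-step1} follows from the choice of $b$.

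\paragraph{Step 2: passing to the carrier}
We show that
\begin{equation}\label{eq-step2}
\sum_{x_1,\dots,x_k\in W'}\bigl\|Z_{x_k}\cdots Z_{x_1}\Psi_t-\tilde f_{x_k}\cdots\tilde f_{x_1}\Psi\bigr\|^2\to0 .
\end{equation}
By \eqref{eq-term}, the operator $Z_x$ has norm at most $C\ell e^j$ on $\cH_{\ge vt-j\ell}$. Decompose $\Psi_t-\Psi$ according to the position of its leftmost particle. Lemma~\ref{lm-dilute}(a) with large $A$ and Lemma~\ref{lm-dilute}(b) show that $Z_{x_k}\cdots Z_{x_1}(\Psi_t-\Psi)$ is negligible.

On $\cH_{\ge vt-\Lambda\ell}$, replacing $Z(z)$ with $Z^W(z)$ changes $Z_x$ by at most $C\ell e^{\Lambda-c\Lambda^2}$ in norm, by \eqref{eq-term}. The finite sum $Z^W(z)$ is analytic, so we can shift the contour to $[-q_0,q_0]$. The two vertical segments contribute a negligible amount because of the factor $e^{-w^2q^2}$. Denote the resulting operator by $Z_x^W$. By Lemma~\ref{lm-free}, for $\Phi\in\cH_W$ we have
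\[
\|Z_x^W\Phi\|\lessapprox\ell^{-1/2}\|\Phi\|,\qquad\|(Z_x^W-\tilde f_x)\Phi\|\lessapprox\cK(\Phi)+\ell^{-1}\|\Phi\|.
\]
Moreover, $\|\tilde f_x\|\lessapprox\ell^{-1/2}$, and $\cK(\tilde f_x\Phi)\le\|\tilde f_x\|\,\cK(\Phi)$ by anticommutation. Hence each term of the sum
\[
\sum_{j=1}^kZ^W_{x_k}\cdots Z^W_{x_{j+1}}\,(Z^W_{x_j}-\tilde f_{x_j})\,\tilde f_{x_{j-1}}\cdots\tilde f_{x_1}\Psi
\]
has norm $\lessapprox\ell^{-(k+1)/2}$. Since $|W'|\lessapprox\ell$, the left side of \eqref{eq-step2} is $\lessapprox\ell^{-1}$.

\paragraph{Step 3: the saddle point}
Write $x_j=vt+y_j\ell$ and $q_j=\xi_j/\ell$, so that $\Im\xi_j=1$. Put $\varphi_0(q):=\varphi(q)-\varphi(0)-vq$. By (A), the vector $Z_{x_k}\cdots Z_{x_1}\Psi_t$ has the same norm as
\[
\int\cdots\int Z(z_k)\cdots Z(z_1)\Psi_0\,\prod_{j=1}^ke^{-w^2q_j^2+it\varphi_0(q_j)-i\xi_jy_j}\,\frac{d\xi_j}{2\pi\ell}.
\]
For fixed $\xi$, we have $w^2q^2\to0$ and $t\varphi_0(q)\to\xi^3/3$. On the whole contour, $|e^{-w^2q^2}|\le2$ and
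\[
t\Im\varphi_0(q)=t\ell^{-1}\varphi_0'(\Re q)+O(t\ell^{-3})\ge c(\Re\xi)^2-C.
\]
Expand the squared norm and apply Proposition~\ref{prop-cauchy} with $\zeta_j=-i\xi_j$. Use the identities
\[
\frac1{\zeta+\bar\zeta'}=\int_0^\infty e^{i(\xi-\bar\xi')u}\,du,\qquad\frac1{2\pi}\int_{\mathbb R+i}e^{i\xi^3/3+i\xi(u-y)}\,d\xi=\Ai(u-y).
\]
By dominated convergence, if $y_1,\dots,y_k$ converge, then
\[
\ell^k\,\|Z_{x_k}\cdots Z_{x_1}\Psi_t\|^2\to\det\bigl[\varkappa K_{\Ai}(-y_i,-y_j)\bigr]_{i,j=1}^k .
\]
The left side is bounded by $C\prod_je^{2y_j}$, which is integrable over $(-\infty,K]^k$.

Combine this with \eqref{eq-step1} and \eqref{eq-step2}. We see that all joint factorial moments of the numbers of particles in intervals $\{y'<y\le y''\}$, where $-\infty\le y'<y''<\infty$, converge in the state $\Psi$ to those of the thinned Airy process. These moments determine the limit law, and $\|\Psi-\Psi_t\|\to0$. This proves the theorem with $\cN_T$ replaced by $\cN_t$.

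\paragraph{Step 4: from good times to all times}
Fix $y_1,\dots,y_j\in\mathbb R$ and $\theta_1,\dots,\theta_j>0$. Take the profile $g(x):=\sum_i\theta_iG(\Lambda(x/\ell-y_i))$ of width $\ell/\Lambda$, and put $F(t):=\E e^{-N(g_t)}$. For each $\varepsilon>0$ and each configuration,
\begin{equation}\label{eq-sandwich}
(1-o(1))\sum_i\theta_i\cN_t(y_i-\varepsilon)\le N(g_t)\le\sum_i\theta_i\cN_t(y_i+\varepsilon)+o(1).
\end{equation}
So along good times with $t/T\to1$, we have $F(t)\to F_\infty:=\E\exp\bigl(-\sum_i\theta_i\mathcal A_\varkappa(-y_i)\bigr)$.

Since $g_t\le Cg^0_t$, assumption (B) with $\theta=-1$ and Lemma~\ref{lm-dilute}(b) give
\[
\partial_tF\ge-C(\Lambda/\ell)^3\,\E N(g_t)\ge-C\Lambda^7/T\qquad\text{for }T/2\le t\le2T.
\]
By Lemma~\ref{lm-dilute}(c), there are good times $t_-\le T\le t_+$ within distance $T\Lambda^{-8}$ of $T$. Then
\[
F(t_-)-C\Lambda^{-1}\le F(T)\le F(t_+)+C\Lambda^{-1},
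\]
so $F(T)\to F_\infty$. The limit is continuous in $y_1,\dots,y_j$. Using \eqref{eq-sandwich} once more, we conclude that the joint Laplace transform of the variables $\cN_T(y_i)$ tends to $F_\infty$. This proves Theorem~\ref{th-general}.\qed

\begin{remark}
For free fermions, $\sum_xz^xf_x$ itself satisfies (A). Wick's theorem then gives Proposition~\ref{prop-cauchy} with $\rho$ in place of $\varkappa$. This explains the free-fermion column of Tab.~\ref{tab}.
\end{remark}

\subsection{Airy phenomenon for the XXZ chain (proof of Theorem~\ref{th-xxz})}

Conjugation by $(-1)^{\sum_xxn_x}$ turns $H$ with anisotropy $\Delta$ into $-H$ with anisotropy $-\Delta$. Since $H$ is real, the transition probabilities do not depend on the direction of time. So we may assume $\Delta>0$. We apply Theorem~\ref{th-general} with
\[
U_t=e^{-itH},\qquad z_*=-i,\qquad\varphi(q)=-\sin q,\qquad v=-1,\qquad\beta=\tfrac12 .
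\]

To verify (A), let $\wb\to0$ along the circle $\Re(1/\wb)=\Delta$. Then $\wc=1-\Delta\wb+O(\wb^2)$. The gate $R$ equals the swap of the probe and the site, multiplied by
\[
1+\wb\bigl(a_p^*a_s+a_s^*a_p-\Delta(n_p-n_s)^2\bigr)+O(\wb^2),
\]
where $p$ and $s$ refer to the probe and the site. Let $\mathsf S$ be the shift of the chain by one site and $\mathsf N$ the number of particles. For a bounded number of particles, $U$ is analytic in $\wb$, and
\[
U=\mathsf S\bigl(1+2\wb(H-\Delta\mathsf N)+O(\wb^2)\bigr),\qquad\lambda(z)=z\bigl(1+2\wb(\cos p-\Delta)+O(\wb^2)\bigr).
\]
Comparing the first two orders in \eqref{eq-ZU} and using $Z\mathsf N=(\mathsf N+1)Z$, we get $ZH=(H+\cos p)Z$. Here $\cos p=\sin q$. The operator $H$ moves the leftmost particle by at most one site. Hence, for a bounded number of particles, it is bounded in each norm with an exponential weight of the position of that particle. So $e^{-itH}$ preserves $\cD$, and we may exponentiate the relation. This gives (A).

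To verify (B), put $\delta_x:=\theta(g_t(x+1)-g_t(x))/2$. The interaction commutes with $N(g_t)$, and $a_x^*a_{x+1}=f_x^*f_{x+1}$. Therefore
\[
\partial_t\|\Phi_t\|^2=\Bigl\langle\Phi_t,\sum_x\bigl(\theta g_t'(x)\,n_x+i\sinh\delta_x\,(f_x^*f_{x+1}-f_{x+1}^*f_x)\bigr)\Phi_t\Bigr\rangle .
\]
We have $i(f_x^*f_{x+1}-f_{x+1}^*f_x)=\nabla_x^*\nabla_x-n_x-n_{x+1}$. Now (B) follows from
\[
\theta^{-1}\sinh\delta_x\le-c|g_t'(x)|,\qquad g_t'(x)-\theta^{-1}(\sinh\delta_x+\sinh\delta_{x-1})=O\bigl(h^{-2}|g_t'(x)|\bigr).
\]
So Theorem~\ref{th-general} applies. Joint convergence of the numbers $\cN_T(y)$ is equivalent to joint convergence of the positions of the first particles.\qed

\subsection{Airy phenomenon for checkers (proof of Theorem~\ref{th-checkers})}

\paragraph{Reduction to sweeps}
Multiply the weight of each vertex by $e^{-i\vartheta/2}$ for each particle passing through it. This does not change any probability. The weights become those of the gate $R$ with
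\[
\wb=\hat ve^{-i\vartheta/2},\qquad\wc=-im\wb,\qquad\Delta=\Re(1/\wb)=\sqrt{1+m^2}\cos(\vartheta/2)>0 .
\]
Put $X:=(t-x)/2$ and $T:=(t+x)/2$. Consider the rectangle of vertices $(x',t')$ formed by the lines $t'-x'=2,4,\dots,2X$ and $t'+x'=2,4,\dots,2T$. Its top vertex is $(x,t)$. We view the lines of the first family as the sites $1,\dots,X$, and those of the second family as successive probes.

Each gate preserves $\mu\otimes\mu$. So after the vertices with $t'+x'\le0$ have acted, the sites enter the rectangle in the state $\mu^{\otimes X}$. The probes enter it empty. The particles counted by $N(x,t)$ are exactly those that leave the rectangle along the sites. Sites beyond $X$ do not affect these. Hence $N(x,t)$ has the law of the number of particles on the sites $1,\dots,X$ in the state $U^T\Psi_0$, for any $L\ge X$.

We apply Theorem~\ref{th-general} to $U_t=U^t$ with
\[
z_*=-\frac{\bar\wb}{|\wb|}=-e^{i\vartheta/2},\qquad v=\frac{1-\hat v}{1+\hat v},\qquad\beta=\frac{\hat v(1-\hat v)}{(1+\hat v)^3}.
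\]
We have $X-vT=(\hat vt-x)/(1+\hat v)$ and $(1+\hat v)^3\beta T\sim\hat v^3m^2t/2$. Thus $(X-vT)/\ell\to-s$, and it suffices to verify (A) and (B).

\paragraph{Exact evolution}
Since $1-2\Delta\wb=-\wb/\bar\wb$, the factor in \eqref{eq-ZU} is the Blaschke factor
\[
\lambda(z)=\frac{\wb}{\bar\wb}\cdot\frac{\bar\wb-z}{1-\wb z}=e^{i\varphi(q)},\qquad\text{where}\quad\varphi'(q)=\frac{1-\hat v^2}{1+\hat v^2+2\hat v\cos q}=v+\beta q^2+O(q^4).
\]
This proves (A).

\paragraph{Flux through one vertex}
Let $e$ be the one-particle vector with amplitude $\wc$ on the probe and $\bar z_*-\wb$ on the site. The gate multiplies its amplitude on the probe by $\bar z_*$. Let $P$ be the orthogonal projection of $\mathbb C^2\otimes\mathbb C^2$ onto the orthogonal complement of $e$ and $\ket{00}$. Put
\[
\mathbf n:=n_p+n_s,\qquad Q_1:=\tfrac12(n_p-vn_s),\qquad Q_2:=\tfrac18(n_p+v^2n_s),\qquad Q_i':=R^*Q_iR .
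\]
Then
\begin{equation}\label{eq-vertex}
Q_1+Q_1'=(1-v)P,\qquad(1-P)(Q_2'-Q_2)(1-P)=0 .
\end{equation}
Indeed, the gate preserves both occupation probabilities of $e$, and their ratio is $|\wc|^2/|\bar z_*-\wb|^2=v$. This gives the second identity and shows that $Q_1+Q_1'$ has zero expectation in $e$. On the one-particle space, $n_p+R^*n_pR$ has eigenvalues $1\pm\hat v$, so $Q_1+Q_1'$ has eigenvalues $0$ and $1-v$. On $\ket{11}$, it equals $1-v$. The first identity follows.

Consider the vertex at which the probe number $t+1$ meets the site $x$, and put $y:=x-v(t+\frac12)$. Define
\[
\tilde R_x:=\exp\Bigl(\tfrac\theta2\bigl(g(y+\tfrac12)n_p+g(y-\tfrac v2)n_s\bigr)\Bigr)\,R\,\exp\Bigl(-\tfrac\theta2\bigl(g(y-\tfrac12)n_p+g(y+\tfrac v2)n_s\bigr)\Bigr).
\]
The factors on the probe cancel between consecutive vertices. So the vectors $\phi_x:=\tilde R_{x-1}\tilde R_{x-2}\cdots(\ket0\otimes\Phi_t)$ interpolate between $\Phi_t$ and $\Phi_{t+1}$. Since $\mathbf n$ commutes with $R$, Taylor expansion at $y$ gives
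\[
\tilde R_x^*\tilde R_x=1+\theta g'(Q_1+Q_1')+\theta g''(Q_2'-Q_2)+\tfrac12\theta^2g'^2(Q_1+Q_1')^2+O\bigl(h^{-2}|\theta g'|\bigr),
\]
where the remainder vanishes on $\ket{00}$. By \eqref{eq-vertex}, we have $|\langle\phi,(Q_2'-Q_2)\phi\rangle|\le C\|P\phi\|\,\|\mathbf n\phi\|$ for each $\phi$. Since $g'<0$ and $h|g''|\le|g'|$, for large $h$ we get
\begin{equation}\label{eq-local}
\theta^{-1}\bigl(\|\phi_{x+1}\|^2-\|\phi_x\|^2\bigr)\le|g'(y)|\bigl(Ch^{-2}\|\mathbf n_x\phi_x\|^2-c\|P_x\phi_x\|^2\bigr).
\end{equation}

\paragraph{Summation over the vertices}
Include the probe in the string $J_x$. Then $f_x$ and $\nabla_x$ commute with $\tilde R_{x'}$ for $x'<x$. The product of these operators $\tilde R_{x'}$ and its inverse are bounded, because $\tilde R_{x'}=R(1+O(|g'|))$ and $\sum|g'|\le C$. Hence $\|f_x\phi_x\|$ and $\|\nabla_x\phi_x\|$ are comparable to $\|f_x\Phi_t\|$ and $\|\nabla_x\Phi_t\|$.

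Next, for each $\phi$ we have
\begin{equation}\label{eq-kernel}
\|\mathbf n_x\phi\|\le C\bigl(\|P_x\phi\|+\|f_x\phi\|\bigr),\qquad\|\nabla_x\phi\|\le C\bigl(\|P_x\phi\|+\|P_{x+1}R_x\phi\|\bigr).
\end{equation}
Up to a common unitary string, these inequalities involve only the probe and two sites. By finite dimension, it suffices to check that each left side vanishes when the right side does. The first one holds because $e$ has a nonzero amplitude on the site. For the second one, suppose that $P_x\phi=P_{x+1}R_x\phi=0$, and consider each number of particles separately. Three particles contradict $P_x\phi=0$. For two particles, $P_x\phi=0$ forces the state $e$ together with an occupied site $x+1$, which contradicts $P_{x+1}R_x\phi=0$. For one particle, the amplitudes on the two sites are in the ratio $1:\bar z_*$, so $\nabla_x\phi=0$.

Finally, $\|\phi_{x+1}-R_x\phi_x\|\le Ch^{-1}\|\mathbf n_x\phi_x\|$. Sum \eqref{eq-local} over $x$ and use \eqref{eq-kernel}. Since $|g'|$ changes by a bounded factor between neighbouring sites, we obtain (B) for large $h$. This proves Theorem~\ref{th-checkers}.\qed

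\section{Conclusions and future work}\label{sec-future}

We have shown that the Airy phenomenon persists under interaction in the unitary six-vertex model and in the XXZ chain, and that the interaction changes the thinning probability from $\rho$ to $\rho(1-\rho)$.

Our theorems describe the window of width $t^{1/3}$ and give no rate of convergence. Uniform estimates up to the light cone, including a many-particle version of the gamma phenomenon of \cite{KDSU}, remain open. So does the crossover between the two laws when the interaction tends to zero as $t\to\infty$.

The randomness of the initial state is used only in Proposition~\ref{prop-cauchy}. We expect a thinned Airy front for thermal and periodic initial states as well, with $\varkappa$ replaced by the occupation of the fastest one-string.

\appendix
\section{Elementary computations}\label{sec-appendix}

For real $p$ near $p_*$, put
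\[
\varrho^2:=|r|^2=4\Delta(\Delta-\cos p)>0,\qquad E:=|D|^2=1+\varrho^2=1+4\Delta^2-4\Delta\cos p .
\]
Note that $r^2=-\varrho^2z$, so $\bar rz=-r$.

\begin{proof}[Proof of Lemma~\ref{lm-contraction}]
For real $p$ and a suitable sign of $\varrho$, we have $B=e^{i\chi}B_0$, where
\[
e^{i\chi}=\frac{e^{ip/2}\sqrt E}D,\qquad B_0=\frac1{\sqrt E}\begin{pmatrix}e^{-ip/2}&i\varrho\\i\varrho&e^{ip/2}\end{pmatrix}\in SU(2).
\]
So $V$ is unitary. The eigenvalues of the Hermitian matrix $zB^{-1}\partial_zB=-iB^{-1}\partial_pB$ are $\chi'\pm\|B_0'\|$. Differentiating in $p$, we find
\begin{equation}\label{eq-delay}
\chi'=\frac{1-4\Delta^2}{2E},\qquad\|B_0'\|^2=\frac1{4E}+\frac{\varrho'^2}{E^2},\qquad\varrho'^2=\frac{\Delta\sin^2p}{\Delta-\cos p}.
\end{equation}
Take $p=p_*$, so that $\cos p\le0$ and $\varrho'^2\le1$. The number $A:=E(1+\chi')=\frac32+2\Delta^2-4\Delta\cos p$ satisfies $A\ge\frac32$ and $E\le2A$. Thus
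\[
A^2>A/2+1\ge E/4+\varrho'^2,\qquad\text{that is,}\qquad1+\chi'>\|B_0'\|.
\]
Hence $1+zV^{-1}\partial_zV$ is positive definite for real $p$ near $p_*$. Expanding $zV$ to first order in $\Im q$, we get $\|zV\|\le e^{-c\Im q}$.

If the site is empty, then $V$ multiplies $\|n_c\psi\|^2$ by $1/E$ for $\psi=\ket{1;0}$ and by $(4+\varrho^2)/(4E)$ for $\psi=\ket{2;0}$. Both factors are less than $1$, and the two images have different particle numbers. Together with $\|n_c\|=2$, this gives \eqref{eq-drain}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm-constants}]
Take $z=z_*$. In the state $\omega\otimes\mu$, the vectors $\ket{0;1}$ and $\ket{1;0}$ have probability $\omega_1(1-\rho)$ each, and $\ket{2;0}$ and $\ket{1;1}$ have probability $\omega_1\rho$ each. Here
\[
\omega_1:=\frac{\nu}{1+\nu+\nu^2}=\frac{\varkappa}{1-\varkappa}.
\]
By \eqref{eq-delay},
\[
\sigma=1+2\omega_1\chi'=\frac{E-4\varkappa\Delta(2\Delta-\cos p)}{(1-\varkappa)E}.
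\]
This number is positive because $1+zV^{-1}\partial_zV$ is positive definite.

The first term of $\alpha$ in \eqref{eq-constants} equals
\[
\frac{\omega_1}E\Bigl(|\Delta z-1|^2+\frac{\varrho^2}4\Bigr)=\frac{\omega_1}E\bigl(1+2\Delta^2-3\Delta\cos p\bigr).
\]
For the second term, we compute
\[
X_1=\omega_1(1-2\rho)\,\frac z{D\bar D}\Bigl(r(\Delta\bar z-1)-\frac{z\bar r}2\Bigr)\ket1=\omega_1(1-2\rho)\,\frac{zr}{2D}\,\ket1,
\]
\[
(1-\cE_{10})\ket1=\Bigl(1-\frac{z^2}D\Bigr)\ket1=-\frac{r^2}{2\Delta D}\,\ket1,\qquad\tr\bigl[\tau(\ket1\otimes\mu)\bigr]=-(1-2\rho)\frac r{2D}.
\]
So the second term equals
\[
\omega_1(1-2\rho)^2\Re\frac{\Delta z}D=\frac{\omega_1}E\,(1-4\varkappa)\,\Delta(2\Delta-\cos p).
\]
Adding the two terms, we get
\[
\alpha=\frac{\omega_1}E\bigl(E-4\varkappa\Delta(2\Delta-\cos p)\bigr)=\omega_1(1-\varkappa)\sigma=\varkappa\sigma.\qedhere
\]
\end{proof}

\end{document}
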